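\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Strong edge-colouring via an asymptotic form\\ of Reed's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The strong chromatic index $\chi'_s(G)$ is the least number of induced
matchings that partition the edges of a graph $G$. We prove
$\chi'_s(G) \leq 1.328\,\Delta(G)^2$ whenever the maximum degree
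$\Delta(G)$ is sufficiently large. This improves the coefficient $1.73$
of Davey, Hurley, de Joannis de Verclos, Kang, and Volec, and the later
coefficient $1.333168$ of Wang; Erd\H{o}s and Ne\v{s}et\v{r}il
conjectured $1.25$. The main new ingredient is a colouring lemma for
arbitrary graphs, proved by moving uncoloured vertices along short random
chains. It implies that Reed's conjecture holds asymptotically:
$\chi(H) \leq \frac12(\Delta(H) + \omega(H)) + o(\Delta(H))$ for every
graph $H$.

Additionally, we prove that every graph $G$ has an induced matching with
at least $4|E(G)|/(5\Delta(G)^2)$ edges. This is the bound predicted by
the Erd\H{o}s--Ne\v{s}et\v{r}il conjecture, and it is sharp for every
even maximum degree.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Two distinct edges of a finite simple graph $G$ \emph{conflict} if they
have a common end or some edge joins them, that is, if they are adjacent
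in the square $L(G)^2$ of the line graph. A \emph{strong edge-colouring}
gives different colours to conflicting edges, so its colour classes are
induced matchings. The \emph{strong chromatic index} is
$\chi'_s(G) := \chi(L(G)^2)$.

A 1985 conjecture of Erd\H{o}s and Ne\v{s}et\v{r}il (see~\cite{FGST})
asserts that $\chi'_s(G) \leq \frac54\Delta(G)^2$, the value attained by
the balanced blow-ups of $C_5$. For large $\Delta(G)$, the greedy
coefficient $2$ was lowered to $1.998$ by Molloy and Reed~\cite{MR97}, to
$1.93$ by Bruhn and Joos~\cite{BJ}, to $1.835$ by Bonamy, Perrett, and
Postle~\cite{BPP}, and to $1.772$ by Hurley, de Joannis de Verclos, and
Kang~\cite{HJK}. With local flag algebras, Davey, Hurley, de Joannis de
Verclos, Kang, and Volec~\cite{DHJKV} reached $1.73$ and
Wang~\cite{WangFlag} reached $1.6388$. All of these proofs rest on the
sparsity of neighbourhoods in $L(G)^2$. Luo, Yu, and Zhou~\cite{LYZ}
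used random vertex orders instead, and settled the bipartite versions of
the problem asymptotically. Wang~\cite{Wang} adapted their idea to
general graphs, obtaining first $\frac43 + o(1)$ and then $1.333168$, the
best coefficient before the present work. Our main result lowers it.

\begin{theorem}[general strong chromatic index bound]
\label{thm:main}
If $\Delta(G)$ is sufficiently large, then
\[
\chi'_s(G) \leq 1.328\,\Delta(G)^2 .
\]
\end{theorem}

The proof needs a colouring lemma whose input is information about
cliques, in place of neighbourhood density. The lemma applies to all
graphs.

\begin{theorem}[clique colouring lemma]
\label{thm:colouring}
For every $\eps \in (0,1)$ the following holds for all sufficiently large
$D$. Let $H$ be a graph with $\Delta(H) \leq D$ in which each vertex $v$
has a list $L(v)$ of colours and a real number $b(v) > 0$. Suppose that
\[
2|L(v)| \geq \deg_H(v) + b(v) + \eps D \quad\text{for every vertex } v,
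\qquad
\sum_{v \in K} \frac{1}{b(v)} \leq 1 \quad\text{for every clique } K .
\]
Then $H$ has a proper colouring in which each vertex receives either a
colour from its list or one of at most $\eps D$ additional colours.
\end{theorem}

Let $\omega(v)$ be the size of a largest clique containing $v$. Taking
$b(v) = \omega(v)$ and all lists equal gives the following.

\begin{corollary}[asymptotic Reed bound]
\label{cor:reed}
As $\Delta(H) \to \infty$,
\[
\chi(H) \leq \max_{v \in V(H)} \frac{\deg_H(v) + \omega(v)}{2} + o(\Delta(H))
\leq \frac{\Delta(H) + \omega(H)}{2} + o(\Delta(H)).
\]
\end{corollary}

\noindent
Reed~\cite{Reed} conjectured that
$\chi \leq \lceil \frac12(\Delta + 1 + \omega) \rceil$ for every graph.
The fractional version is known~\cite[Chapter~21]{MRbook}. For the
chromatic number itself, the best earlier bound of this shape that we
know of is $\lceil 0.881(\Delta + 1) + 0.119\,\omega \rceil$ for large
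$\Delta$~\cite{HJK}.

Theorem~\ref{thm:main} falls short of the conjectured $\frac54$;
Remark~\ref{rem:open} states an inequality, which we have not proved,
that would close the gap asymptotically. We do obtain the conjectured
constant for the largest size $\nu_s(G)$ of a single induced matching.

\begin{theorem}[sharp induced matching bound]
\label{thm:matching}
Every graph $G$ satisfies
$|E(G)| \leq \frac54\,\Delta(G)^2\,\nu_s(G)$.
\end{theorem}

\noindent
Disjoint copies of a balanced blow-up of $C_5$ give equality. The case
$\nu_s(G) = 1$ is due to Chung, Gy\'arf\'as, Tuza, and
Trotter~\cite{CGTT}, and the case $\Delta(G) = 4$ to Joos and
Nguyen~\cite{JN}.

The proofs run as follows. For Theorem~\ref{thm:main} we colour most
edges with Wang's random star forests, tuned to favour edges with many
conflicts. The remaining edges are coloured with
Theorem~\ref{thm:colouring}, which is most efficient on edges with few
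conflicts; its input is the strong clique theorem of Lu, Qiao, Ying, and
Song~\cite{LQYS}. For Theorem~\ref{thm:colouring} we take a partial
colouring with as few uncoloured vertices as possible. An uncoloured
vertex can take over any colour that only one of its neighbours has, a
recolouring step familiar from the work of Mozhan~\cite{Mozhan}. The
uncoloured vertices that can take the colour of a given vertex form a
clique, by the exchange argument behind Fajtlowicz's bound~\cite{Fajt} and
the fractional Reed bound. We show that repeating the step at random
therefore spreads the uncoloured vertices out at a geometric rate.

\paragraph{Note on computation.}
The cited strong clique theorem was proved by the flag algebra method.
The arguments of this paper need no computer.

\paragraph{Organisation.}
Section~\ref{sec:forests} recalls Wang's construction.
Section~\ref{sec:cliques} puts the strong clique theorem into a form that
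survives random sampling of edges. Section~\ref{sec:general} proves
Theorem~\ref{thm:main} from Theorem~\ref{thm:colouring} and compares it
with Wang's bound. Section~\ref{sec:colouring} proves
Theorem~\ref{thm:colouring}, and Section~\ref{sec:matching} proves
Theorem~\ref{thm:matching}.

\section{Random star forests: recap}
\label{sec:forests}

\subsection{Notation and a reduction to regular graphs}

Write $\Delta = \Delta(G)$. For an edge $e = uv$ put
$S(e) := N(u) \cup N(v)$. An edge meets $S(e)$ if and only if it equals
$e$ or conflicts with $e$. Let $n(e)$ be the number of such edges, and
put $\rho(e) := n(e)/\Delta^2 \leq 2$.

Every graph of maximum degree $\Delta$ is an induced subgraph of a
$\Delta$-regular graph: repeatedly take two copies and join the two
copies of each vertex of degree less than $\Delta$. Strong
edge-colourings restrict to induced subgraphs, so in
Sections~\ref{sec:forests}--\ref{sec:general} we assume that $G$ is
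$\Delta$-regular. Asymptotic notation there refers to
$\Delta \to \infty$ and is uniform over graphs and edges.

\subsection{The forests}

The following construction is from~\cite[Section~2]{Wang}. Give the
vertices independent exponential times of mean $1$, and give each
neighbourhood an independent uniformly random order. At first all
vertices are \emph{uncovered}. If a vertex is uncovered when its time
comes, it becomes a \emph{centre}, its uncovered neighbours become its
\emph{leaves}, and it and its leaves become covered. The edges from
centres to their leaves form a star forest. Order them by the time of
the centre, and within a star by the order on the centre's neighbourhood.

The \emph{rank} of a star edge $uv$ with centre $u$ is the number of
vertices of $S(uv)$ covered before $u$ becomes a centre, plus the number
of leaves of $u$ preceding $v$. An earlier centre cannot lie in $S(uv)$,
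since it would have covered $u$ or $v$. So a conflicting edge of an
earlier star has its leaf in $S(uv)$, and the rank is an upper bound on
the number of earlier star edges conflicting with $uv$.

Put $T := (\log\Delta)/\Delta$. Let $F_k$ be the ordered set of star
edges of rank less than $k$ whose centre has time at most $T$. Each edge
of $F_k$ conflicts with fewer than $k$ earlier edges of $F_k$. We use the
following consequence of the Lov\'asz local lemma.

\begin{lemma}[{\cite[Lemma~2.1]{Wang}}]
\label{lem:wang}
Let $I \subseteq \{1, \dots, 3\Delta\}$, $E_0 \subseteq E(G)$ and
$\ell := \lceil \sqrt{\Delta}\,\rceil$. Suppose that
$\sum_{k \in I} \Pr(e \in F_k) \geq m_e$ for all $e \in E_0$, where the
$m_e$ lie between two fixed positive constants. Then, for $\Delta$
sufficiently large, one can choose $\ell$ outcomes of $F_k$ for each
$k \in I$ so that every $e \in E_0$ lies in at least $(m_e - o(1))\ell$
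of the chosen forests.
\end{lemma}

\section{Strong cliques and their containers}
\label{sec:cliques}

A \emph{strong clique} is a set of pairwise conflicting edges.

\begin{theorem}[strong clique theorem~\cite{LQYS}]
\label{thm:clique}
In a graph of maximum degree at most $d$, every strong clique has at most
$\frac54 d^2$ edges.
\end{theorem}

We will need to control all strong cliques in a random set of edges.
There may be too many for a union bound, so we cover them by few sets, in
the manner of Kleitman and Winston~\cite{KW}.

\begin{lemma}[containers for strong cliques]
\label{lem:containers}
Fix $\eps > 0$ and let $\Delta$ be sufficiently large. For each edge $e$
there is a family $\mathcal{C}_e$ of $\Delta^{O(1)}$ sets, each consisting
of at most $(\frac54 + \eps)\Delta^2$ edges meeting $S(e)$, such that every
strong clique containing $e$ is a subset of some member of
$\mathcal{C}_e$.
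\end{lemma}

\begin{proof}
Let $d$ be a constant, large in terms of $\eps$, and put
$\delta := d^{-4}$. For a strong clique $Q \ni e$, let $Y(Q)$ be the set
of edges that meet $S(f)$ for every $f \in Q$; thus
$|Y(Q)| \leq 2\Delta^2$. Let $Y^*(Q)$ be the set of $f \in Y(Q)$ such that
all but at most $\delta\Delta^2$ edges of $Y(Q)$ meet $S(f)$. Let
$\mathcal{C}_e$ consist of the sets $Y^*(Q)$ with $|Q| \leq 1 + 2/\delta$.

Given a strong clique $K \ni e$, start with $Q = \{e\}$, and while some
$f \in K$ is outside $Y^*(Q)$, add $f$ to $Q$. We always have
$K \subseteq Y(Q)$, and each step removes more than $\delta\Delta^2$ edges
from $Y(Q)$. So the process stops with
$K \subseteq Y^*(Q) \in \mathcal{C}_e$.

It remains to bound the size of $Y^* = Y^*(Q)$, which contains at most
$\delta\Delta^4$ non-conflicting pairs. Sample each vertex of $G$
independently with probability $d/\Delta$, and let $G'$ be induced by the
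sampled vertices with at most $d + d^{2/3}$ sampled neighbours. By
Chebyshev's inequality, each edge lies in $G'$ with probability at least
$(1 - O(d^{-1/3}))\,d^2/\Delta^2$. A non-conflicting pair has four
distinct ends, so the expected number of such pairs of $Y^*$ in $G'$ is at
most $\delta d^4 = 1$. Deleting one edge of each from $Y^* \cap E(G')$
leaves a strong clique of $G'$. By Theorem~\ref{thm:clique},
\[
\bigl(1 - O(d^{-1/3})\bigr)\frac{d^2}{\Delta^2}\,|Y^*| - 1
\leq \tfrac54\bigl(d + d^{2/3}\bigr)^2 ,
\]
and so $|Y^*| \leq (\frac54 + \eps)\Delta^2$ for $d$ large.
\end{proof}

\section{A general bound}
\label{sec:general}

We prove Theorem~\ref{thm:main}, taking Theorem~\ref{thm:colouring} for
granted until Section~\ref{sec:colouring}. Following Wang, we discard the
forests of small index. We keep
\[
I := \bigl\{ k \in \mathbb{Z} : \tfrac23\Delta < k \leq 2\Delta + \lceil 1/T \rceil \bigr\},
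\qquad\text{so that}\qquad
\sum_{k \in I} k = \bigl(\tfrac{16}{9} + o(1)\bigr)\Delta^2 .
\]

\subsection{A coverage bound}

The cost of the discarded forests is measured by the function
\[
\varphi(x) := \frac{(1 - \frac32 x)^2}{1 - x} \quad (0 \leq x < \tfrac23),
\qquad
\varphi(x) := 0 \quad (x \geq \tfrac23).
\]
It takes values in $[0,1]$ and satisfies
\begin{equation}
\label{eq:phi}
\varphi(y + x) \leq \varphi(y)\varphi(x),
\qquad
(2 + x)\varphi(x) \leq (1 - x)(2 - x)
\qquad (y \geq 0,\ 0 \leq x \leq 1).
\end{equation}
The first inequality holds because $\varphi(0) = 1$ and $\log\varphi$ is
concave on $[0, \frac23)$. The second follows from
$(1 - x)^2(2 - x) - (1 - \frac32 x)^2(2 + x) = \frac14 x^2(10 - 13x)$.

Fix an edge $e = uv$ and write $S = S(e)$. Let $\tau$ be the first time at
which a vertex of $S$ becomes a centre. Until then $u$ and $v$ are
uncovered, so $\tau$ is finite. Let $P_\tau$ be the number of vertices of
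$S$ covered before time $\tau$.

\begin{lemma}[covered vertices]
\label{lem:potential}
$\E\,\varphi(P_\tau/\Delta) \leq 1/\rho(e)$.
\end{lemma}

\begin{proof}
Consider a moment before $\tau$ at which the set of uncovered vertices is
$U$. The next centre is uniform in $U$. Put $y := |S \setminus U|/\Delta$,
and let $R\Delta^2$ be the number of edges between $U \cap S$ and
$U \setminus S$. Let $\psi(U)$ be the conditional expectation of
$\varphi(P_\tau/\Delta)$. We show by induction on $|U|$ that
\begin{equation}
\label{eq:potential}
\psi(U) \leq \frac{2\varphi(y)}{2 + R}.
\end{equation}

For $z \in U \setminus S$ put
\[
x_z := \frac{|N(z) \cap U \cap S|}{\Delta},
\qquad
s_z := \frac{1}{\Delta} \sum_{z' \in N(z) \cap (U \setminus S)} x_{z'} .
\]
Then $\sum_z x_z = R\Delta$. Also $\sum_z s_z \leq \sum_z x_z(1 - x_z)$,
because $z$ has at most $(1 - x_z)\Delta$ neighbours outside $S$.

If the next centre lies in $S$, then $\varphi(P_\tau/\Delta) = \varphi(y)$.
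If it is $z \in U \setminus S$, then $y$ becomes $y + x_z$ and $R$ becomes
some $R' \geq 0$ with $0 \leq R - R' \leq x_z + s_z$. Since
$2/(2 + R') \leq (2 + R - R')/(2 + R)$, the induction hypothesis
and~\eqref{eq:phi} bound the new value of $\psi$ by
\[
\frac{\varphi(y)\varphi(x_z)(2 + x_z + s_z)}{2 + R}
\leq \frac{\varphi(y)}{2 + R}\bigl(2 - 3x_z + x_z^2 + s_z\bigr).
\]
Summing over the next centre, we obtain
\[
|U|\,\psi(U) \leq \frac{\varphi(y)}{2 + R}
\Bigl( 2|U| + R\,|U \cap S| + \sum_z \bigl(-3x_z + x_z^2 + s_z\bigr) \Bigr).
\]
The last sum is at most $-2\sum_z x_z = -2R\Delta$, and
$|U \cap S| \leq 2\Delta$. This proves~\eqref{eq:potential}.

Finally take $U = V(G)$. Then $y = 0$ and
$2n(e) = \Delta|S| + R\Delta^2 \leq (2 + R)\Delta^2$, so the right-hand
side of~\eqref{eq:potential} is at most $1/\rho(e)$.
\end{proof}

The calculation in the next proof is that of~\cite[Lemma~2.3]{Wang}, with
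a different cut-off.

\begin{lemma}[coverage bound]
\label{lem:coverage}
Every edge $e$ satisfies
\[
\sum_{k \in I} \Pr(e \in F_k) \geq m_e := \frac32 - \frac{2}{9\rho(e)} .
\]
\end{lemma}

\begin{proof}
Put $q := |N(u) \cap N(v)| = 2\Delta - |S|$. At a time before $\tau$, let
$a$, $a_u$, $a_v$ be the numbers of uncovered vertices in $S$, $N(u)$,
$N(v)$. Put $P := |S| - a$ and
$j := \max(0, \lfloor \frac23\Delta \rfloor - P)$, and note that
$j \leq a_u, a_v$. If $u$ becomes a centre at this time, then the rank of
$e$ is uniform on $\{P, \dots, P + a_u - 1\}$. The expected number of
$k \in I$ exceeding the rank is then
\[
g_u := 2\Delta + \lceil 1/T \rceil - P - \frac{a_u - 1}{2} - \frac{j(j+1)}{2a_u}
\geq \frac1T + a + q - \frac{a_u}{2} - \frac{j^2}{2a_u}.
\]
Define $g_v$ likewise. We have $a_u + a_v \leq a + q$ and
$(\Delta - a_u) + (\Delta - a_v) \leq P + q$. If $j > 0$, then
$a_u, a_v \geq \Delta - P > 0$, and so
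\[
\frac{\Delta}{a_u} + \frac{\Delta}{a_v}
\leq 2 + \frac{P + q}{\Delta - P} = \frac{a + 2q}{\Delta - P}.
\]
Whether or not $j > 0$, it follows that
\[
g_u + g_v
\geq \frac2T + \frac32(a + q) - \frac29\,\varphi(P/\Delta)(a + 2q)
\geq \frac2T + a\Bigl(\frac32 - \frac29\,\varphi(P/\Delta)\Bigr).
\]

Each uncovered vertex becomes a centre at rate $1$. In particular, $\tau$
occurs at rate $a$. Hence
\[
\sum_{k \in I} \Pr(e \in F_k)
= \E \int_0^{\min(\tau, T)} (g_u + g_v)\,dt
\geq 2\Pr(\tau > T)
+ \E\Bigl[\Bigl(\frac32 - \frac29\,\varphi(P_\tau/\Delta)\Bigr)\mathbf{1}_{\tau \leq T}\Bigr].
\]
This is at least $\frac32 - \frac29\,\E\,\varphi(P_\tau/\Delta)$, and
Lemma~\ref{lem:potential} applies.
\end{proof}

\subsection{A three-way split of the edges}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An edge with $\rho(e) \leq 1.328$ conflicts with fewer than
$\lfloor 1.328\,\Delta^2 \rfloor$ edges and can be coloured greedily at
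the end. So it suffices to colour $E_0 := \{e : \rho(e) > 1.328\}$. Put
$\eps := 10^{-6}$. Fix the families $\mathcal{C}_e$ of
Lemma~\ref{lem:containers}, and the forests given by
Lemmas~\ref{lem:wang} and~\ref{lem:coverage}.

Independently for each $e \in E_0$, declare $e$ to be
\begin{align*}
&\text{\emph{early} with probability} & p_e &:= 0.054\,(\rho(e) - 1.328),\\
&\text{\emph{late} with probability} & r_e &:= 0.108\,(2.578 - \rho(e)),
\end{align*}
and otherwise assign it to a uniformly random chosen forest containing it.
Note that $r_e \geq 0.06$ and
\begin{equation}
\label{eq:split}
2p_e + r_e = 0.135,
\qquad
1 - p_e - r_e = 0.865 + 0.054\,(\rho(e) - 1.328) \leq 0.6491\,m_e .
\end{equation}
Since $m_e$ is concave in $\rho(e)$, the inequality need only be checked
at $\rho(e) = 1.328$ and $\rho(e) = 2$. There it reads
$0.865 \leq 0.86503\ldots$ and $0.901288 \leq 0.90152\ldots$. Thus an edge
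is assigned to any given forest with probability at most
$(0.6491 + o(1))/\ell$.

We claim that some outcome has the following properties for every
$e \in E_0$.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item \label{p1} For each chosen forest containing $e$, of index $k$ say,
at most $(0.6491 + o(1))k/\ell + \Delta^{3/8}$ of its earlier edges that
conflict with $e$ are assigned to it.
\item \label{p2} If $e$ conflicts with $x_e$ early and $y_e$ late edges,
then $2x_e + y_e \leq (0.135\,\rho(e) + \eps)\Delta^2$.
\item \label{p3} For each $Y \in \mathcal{C}_e$, the sum of $1/r_f$ over
the late edges $f \in Y$ is at most $(\frac54 + 2\eps)\Delta^2$.
\end{enumerate}
Each quantity here is a sum of independent bounded variables.
In~\ref{p1} the mean is $O(\sqrt{\Delta})$ and we allow a deviation of
$\Delta^{3/8}$. In~\ref{p2} and~\ref{p3} there are at most $2\Delta^2$
terms and we allow a deviation of $\eps\Delta^2$. By the Chernoff--Hoeffding
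bounds, each condition fails with probability
$\exp(-\Omega(\Delta^{1/4}))$. There are $\Delta^{O(1)}$ conditions for
each $e$, and they depend only on the choices for edges meeting $S(e)$.
The local lemma proves the claim.

Colour the edges assigned to each forest greedily in the order of that
forest, with a separate palette for each. By~\ref{p1}, the number of
colours used is at most
\[
(0.6491 + o(1)) \sum_{k \in I} k + O\bigl(\ell\,|I|\,\Delta^{3/8}\bigr)
= \bigl(\tfrac{16}{9} \cdot 0.6491 + o(1)\bigr)\Delta^2
\leq 1.15396\,\Delta^2 .
\]

Now take a new palette of $N := \lceil 0.17403\,\Delta^2 \rceil$ colours.
By~\ref{p2} we have $x_e < N$, so the early edges can be coloured greedily
from it. Let $H$ be the subgraph of $L(G)^2$ induced by the late edges.
For a late edge $e$, let its list $L(e)$ consist of the colours of the new
palette that are used on no early edge conflicting with $e$. Since
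$2 \cdot 0.17403 = 0.135 \cdot 2.578 + 30\eps$, property~\ref{p2} gives
\[
2|L(e)| - \deg_H(e) \geq 2N - 2x_e - y_e
\geq \bigl(\tfrac54 r_e + 29\eps\bigr)\Delta^2 .
\]
So the first hypothesis of Theorem~\ref{thm:colouring} holds with
$D := 2\Delta^2$ and $b(e) := (\frac54 + 2\eps)\,r_e\Delta^2$. The second
holds by~\ref{p3}, because a clique of $H$ containing $e$ lies in a member
of $\mathcal{C}_e$. Theorem~\ref{thm:colouring} colours the late edges
using at most $2\eps\Delta^2$ further colours. In total we have used at
most $(1.15396 + 0.17403 + 2\eps)\Delta^2 + 1 < 1.328\,\Delta^2$ colours.
\end{proof}

\subsection{Comparison with the previous best bound}

Wang~\cite{Wang} saves about $0.00017$ on the coefficient $\frac43$, and
Theorem~\ref{thm:main} saves about $0.0053$. Both proofs discard forests
of small index, which helps the edges with $\rho(e) > \frac43$ and harms
the others. There are three differences.
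\begin{enumerate}
\item Wang deals with the harmed edges by an extension argument that needs
a small edge cut around them. Theorem~\ref{thm:colouring} needs no such
structure.
\item Lemma~\ref{lem:potential} holds for every edge and allows the
cut-off $\frac23\Delta$, in place of $\frac{25}{42}\Delta$.
\item We use Theorem~\ref{thm:clique}, in place of the coefficient
$2607/1987$ of Kumar, Mohar, and Pragada~\cite{KMP}.
\end{enumerate}

\begin{remark}
\label{rem:open}
Suppose that every strong clique $K$ satisfied
\[
\sum_{e \in K} \frac{1}{\frac52\Delta^2 - n(e)} \leq 1 .
\]
Then Theorem~\ref{thm:colouring}, applied to $L(G)^2$ with
$b(e) = \frac52\Delta^2 - n(e)$, would give
$\chi'_s(G) \leq (\frac54 + o(1))\Delta^2$. The balanced blow-ups of $C_5$
attain equality, and the inequality would imply Theorem~\ref{thm:clique}
because $n(e) \geq |K|$ for $e \in K$. We do not know whether it holds.
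\end{remark}

\section{The clique colouring lemma}
\label{sec:colouring}

We prove Theorem~\ref{thm:colouring}. A vertex with $|L(v)| > D$ can be
deleted and coloured last, so we may assume that $|L(v)| \leq D$, and
hence $b(v) \leq 2D$, for all $v$. Put $\beta(v) := b(v) + \eps D/2$ and
$\theta := (1 + \eps/4)^{-1}$. Then $\beta(v) \geq b(v)/\theta$, so
\begin{equation}
\label{eq:theta}
\sum_{v \in K} \frac{1}{\beta(v)} \leq \theta
\qquad\text{for every clique } K .
\end{equation}
Fix an integer $t_0$ with $\theta^{t_0} \leq \eps/6$. In this section,
implied constants depend only on $\eps$.

A \emph{partial colouring} is a proper colouring of some of the vertices
from their lists. Its uncoloured vertices are \emph{holes}, and it is
\emph{maximum} if it has as few holes as possible. We will find a maximum
partial colouring in which every vertex is adjacent to at most
$\eps D - 1$ holes. The holes can then be coloured greedily with the
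additional colours.

\subsection{Chains}

Fix a maximum partial colouring $c$. All the definitions below refer to
$c$. Write $u \to v$ if $v$ is a coloured neighbour of $u$, the colour
$c(v)$ lies in $L(u)$, and no other neighbour of $u$ has this colour. For
$0 \leq t \leq t_0$, a \emph{$t$-chain} is a sequence
\[
v_0 \to v_1 \to \dots \to v_t
\]
in which $v_0$ is a hole and the colours $c(v_1), \dots, c(v_t)$ are
distinct. Its \emph{end} is $v_t$, and for $t \geq 1$ its \emph{last
colour} is $c(v_t)$. To \emph{shift} the chain is to give $v_{i-1}$ the
colour $c(v_i)$ for $1 \leq i \leq t$ and to leave $v_t$ uncoloured.

Two chains $(u_i)$ and $(v_j)$ \emph{clash at $(i,j)$} if
\begin{itemize}
\item $u_i = v_j$; or
\item $i, j \geq 1$, $c(u_i) = c(v_j)$, and $u_{i-1}$ is adjacent to
$v_{j-1}$.
\end{itemize}
They are \emph{compatible} if they clash nowhere. Shifting any set of
pairwise compatible chains at once gives another maximum partial
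colouring. Indeed, the number of holes is unchanged. If a vertex receives
a new colour, then its only neighbour of that colour loses it, and no
neighbour receives the same new colour.

Consider a $t$-chain with $t < t_0$ and end $v$. Every colour in
$L(v) \setminus \{c(v_1), \dots, c(v_t)\}$ appears on a neighbour of $v$,
since otherwise we could shift the chain and then colour $v$. At least
\[
2(|L(v)| - t) - \deg_H(v) \geq b(v) + \eps D - 2t \geq \beta(v)
\]
of these colours appear on exactly one neighbour. So the chain has at
least $\beta(v)$ extensions to a $(t+1)$-chain, and they have distinct
last colours.

Starting from a hole, grow a random chain by repeatedly choosing a uniform
extension. The \emph{weight} $w(P)$ of a $t$-chain $P$ is the probability
that the first $t$ steps from its hole produce $P$. The weight of a family
is the sum of the weights of its members. The extensions of a chain $P$
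with end $v$ have total weight $w(P)$, and each has weight at most
\begin{equation}
\label{eq:step}
\frac{w(P)}{\beta(v)} \leq \frac{2\,w(P)}{\eps D}.
\end{equation}

\begin{lemma}[clashes are rare]
\label{lem:clash}
There is a constant $C = C(\eps)$ such that, for every chain $P$ and every
$t \leq t_0$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the $t$-chains that clash with $P$ have total weight at most $C$;
\item the $t$-chains $Q$ with a given last colour such that $P$ and $Q$
clash at some $(i,j)$ with $j < t$ have total weight at most $C/D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:step} and induction, the $j$-chains with a given end have
total weight at most $(2/\eps)^j$. Write $P = (u_i)$ and fix $(i,j)$. The
$j$-chains with end $u_i$ have weight $O(1)$. If $i, j \geq 1$, the
$(j-1)$-chains ending in $N(u_{i-1})$ have weight $O(D)$, so their
extensions with last colour $c(u_i)$ have weight $O(1)$
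by~\eqref{eq:step}. Thus the $j$-chains that clash with $P$ at $(i,j)$
have weight $O(1)$. Extending them to $t$-chains preserves the total
weight. If $j < t$, prescribing the last colour multiplies it by at most
$2/(\eps D)$. There are $O(1)$ pairs $(i,j)$.
\end{proof}

\subsection{A contraction bound}

We want to show that little weight arrives at any one vertex. Chains with
a common end clash with each other, and the induction works for this more
general kind of family.

\begin{lemma}[contraction]
\label{lem:contraction}
Let $1 \leq t \leq t_0$, and let $\mathcal{F}$ be a family of pairwise
clashing $t$-chains with the same last colour. Then
$w(\mathcal{F}) \leq \theta^t + O(1/D)$. In particular, this bounds the
weight of the $t$-chains with any given end.
\end{lemma}

\begin{proof}
Let $\alpha$ be the common last colour. Let $\mathcal{F}'$ be the family
of $(t-1)$-chains obtained by deleting the ends. Each member of
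$\mathcal{F}'$ extends to exactly one member of $\mathcal{F}$, and contains
no vertex of colour $\alpha$. We claim that
\begin{equation}
\label{eq:adjacent}
\text{any two compatible chains in $\mathcal{F}'$ have adjacent ends.}
\end{equation}
Suppose that $P, Q \in \mathcal{F}'$ are compatible and that their ends
$u, v$, which are distinct, are not adjacent. Their extensions in
$\mathcal{F}$ clash, and can do so only at $(t,t)$. As $u$ and $v$ are not
adjacent, the extensions have the same end $x$. Shift $P$ and $Q$; this
does not change the set of vertices of colour $\alpha$. Now uncolour $x$
and give colour $\alpha$ to both $u$ and $v$. The result is a partial
colouring with fewer holes than $c$. This contradiction
proves~\eqref{eq:adjacent}.

Let $\pi(v)$ be the weight of the chains in $\mathcal{F}'$ with end $v$.
By~\eqref{eq:step},
\begin{equation}
\label{eq:inflow}
w(\mathcal{F}) \leq \sum_v \frac{\pi(v)}{\beta(v)} .
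\end{equation}
If $t = 1$, then $\mathcal{F}'$ is a set of holes, each of weight $1$. It
is a clique by~\eqref{eq:adjacent}, and~\eqref{eq:theta} gives
$w(\mathcal{F}) \leq \theta$. Now let $t \geq 2$ and use induction. Call
$v$ \emph{heavy} if $\pi(v) > 2C/D$, and \emph{light} otherwise.

\emph{Light vertices.} Fix any $P \in \mathcal{F}'$.
By~\eqref{eq:adjacent}, every chain in $\mathcal{F}'$ either clashes with
$P$ or ends at one of the at most $D$ neighbours of the end of $P$. By
Lemma~\ref{lem:clash}(a), the sum of $\pi(v)$ over light $v$ is at most
$C + 2C$. So the light vertices contribute $O(1/D)$ to~\eqref{eq:inflow}.

\emph{Heavy vertices.} Let $u$ and $v$ be heavy with $c(u) \neq c(v)$.
Consider the pairs $(P,Q)$ of chains in $\mathcal{F}'$ with ends $u$ and
$v$ respectively, weighted by $w(P)w(Q)$. No such pair clashes at
$(t-1, t-1)$. Applying Lemma~\ref{lem:clash}(b) once with $P$ fixed and
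once with $Q$ fixed, we see that the clashing pairs have weight at most
\[
\pi(u)\,\frac{C}{D} + \pi(v)\,\frac{C}{D} < \pi(u)\pi(v).
\]
So some pair is compatible, and $u$ is adjacent to $v$
by~\eqref{eq:adjacent}.

For each colour that appears on a heavy vertex, choose a heavy vertex of
that colour with $\beta(v)$ least. We have just shown that the chosen
vertices form a clique $K$. The chains in $\mathcal{F}'$ with any one last
colour have equal or non-adjacent ends, so they pairwise clash
by~\eqref{eq:adjacent}. By induction their weight is at most
$\theta^{t-1} + O(1/D)$. Hence, by~\eqref{eq:theta}, the heavy vertices
contribute at most
\[
\bigl(\theta^{t-1} + O(1/D)\bigr) \sum_{v \in K} \frac{1}{\beta(v)}
\leq \theta^t + O(1/D)
\]
to~\eqref{eq:inflow}.
\end{proof}

\subsection{Dispersing the holes}

\begin{proof}[Proof of Theorem~\ref{thm:colouring}]
Let $h(v)$ be the number of holes adjacent to $v$. Choose a maximum partial
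colouring $c$ for which $\max_v h(v)$ is least, and suppose for a
contradiction that $\max_v h(v) > \eps D - 1$.

Put $p := D^{-2/3}$. Independently for each hole, with probability $p$,
grow a random $t_0$-chain from it, and call that chain \emph{selected}.
Discard every selected chain that clashes with another selected chain, and
shift the rest. The result is a maximum partial colouring. Put
$r := 12t_0 + 15$, and consider the following conditions at a vertex $v$.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item \label{d1} At most $\eps pD/4$ selected chains end in $N(v)$.
\item \label{d2} If $h(v) \geq \eps D/2$, then at least $\eps pD/3$
selected chains start in $N(v)$.
\item \label{d3} At most $4r^2$ chains starting in $N(v)$ are discarded.
\end{enumerate}

The counts in~\ref{d1} and~\ref{d2} are sums of independent indicators,
one for each hole. The first has mean at most $\eps pD/5$, by
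Lemma~\ref{lem:contraction} and the choice of $t_0$. The second has mean
$p\,h(v)$. By the Chernoff bound, each condition fails with probability
$\exp(-\Omega(D^{1/3}))$.

For~\ref{d3}, note that any distinct chains $P_1, \dots, P_s$ are all
selected with probability at most $\prod_i p\,w(P_i)$. Call two distinct
selected chains a \emph{bad pair} if they clash and at least one starts in
$N(v)$. By Lemma~\ref{lem:clash}(a), the sum of $p^2 w(P)w(Q)$ over all
possible bad pairs is at most $p^2 CD = CD^{-1/3}$. So the probability
that there are $r$ disjoint bad pairs is $O(D^{-r/3})$. Similarly, the
probability that a member of some bad pair clashes with $r$ further
selected chains is at most $2CD^{-1/3}(pC)^r = O(D^{-r/3})$. If neither
event occurs, then the graph formed by the bad pairs has maximum degree at
most $r$ and no matching of size $r$. It then has at most $2r^2$ edges,
and~\ref{d3} holds.

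So the conditions at $v$ fail with probability $O(D^{-4t_0 - 5})$. They
depend only on the choices made at holes within distance $2t_0 + 2$ of
$v$, and are therefore mutually independent of the conditions at all but
$O(D^{4t_0 + 4})$ other vertices. By the local lemma, some outcome
satisfies~\ref{d1}--\ref{d3} at every vertex.

In that outcome, if $h(v) \geq \eps D/2$, then the number of holes
adjacent to $v$ falls by at least $\eps pD/12 - 4r^2 > 0$. Otherwise it
remains below $\eps D/2 + \eps pD/4 < \eps D - 1$. So $\max_v h(v)$
decreases, contrary to the choice of $c$.
\end{proof}

\section{Erd\H{o}s--Ne\v{s}et\v{r}il for induced matchings}
\label{sec:matching}

We prove Theorem~\ref{thm:matching}. Here $G$ need not be regular and
$\Delta = \Delta(G)$ is arbitrary. The use of degree sums in the next proof
follows Faron and Postle~\cite{FP}.

\begin{lemma}[an edge with few conflicts]
\label{lem:edge}
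Let $H$ be an induced subgraph of $G$ whose edge set is a nonempty strong
clique. Then some edge $e$ of $H$ satisfies
$n(e) + |E(H)| \leq \frac52\Delta^2$.
\end{lemma}

\begin{proof}
Choose $e = uv \in E(H)$ with $\deg_H(u) + \deg_H(v)$ greatest. Put
$S := S(e)$, taken in $G$, and $q := |N_G(u) \cap N_G(v)|$. The set
$Z := V(H) \setminus S$ is independent. Write $e(A,B)$ for the number of
edges between disjoint sets $A$ and $B$. The degrees in $G$ of the
vertices of $S$ sum to $n(e) + |E(G[S])|$, so
\[
n(e) + |E(H)| \leq \Delta(2\Delta - q) + e(S \cap V(H), Z)
\leq 2\Delta^2 + e(A, Z) + e(A', Z),
\]
where $A := N_H(v) \setminus N_H(u)$ and $A' := N_H(u) \setminus N_H(v)$.
By symmetry it suffices to show that $e(A,Z) \leq \Delta^2/4$.

Choose $x \in A$ with the most neighbours in $Z$. Put
$Y := N_H(x) \cap Z$, which we may assume is nonempty, and
$a := |N_H(x) \cap A|$. Suppose that some $x' \in A$ not adjacent to $x$
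has a neighbour $z' \in Z \setminus Y$. By the choice of $x$, some
$z \in Y$ is not adjacent to $x'$. Then $xz$ and $x'z'$ do not conflict,
a contradiction. So every edge between $A$ and $Z$ meets $N_H(x) \cap A$
or $Y$, and
\begin{equation}
\label{eq:cut}
e(A, Z) \leq \sum_{z \in Y} \bigl(a + |N_H(z) \cap A|\bigr).
\end{equation}

Let $z \in Y$. The vertex $u$ is neither equal nor adjacent to $x$ or $z$,
and every edge of $H$ at $u$ conflicts with $xz$. So each vertex of
$N_H(u)$ is adjacent to $x$ or $z$. The sets $N_H(u)$, $A$ and $Z$ are
disjoint, whence
\[
\deg_H(u) + a + |Y| + |N_H(z) \cap A|
\leq \deg_H(x) + \deg_H(z) \leq \deg_H(u) + \deg_H(v).
\]
Each summand in~\eqref{eq:cut} is therefore at most $\Delta - |Y|$, and
$e(A,Z) \leq |Y|(\Delta - |Y|) \leq \Delta^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Among the largest induced matchings of $G$, choose $M$ with
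$\sum_{e \in M} n(e)$ least. For $e \in M$, let $H_e$ be obtained from $G$
by deleting the vertices of $S(f)$ for all $f \in M \setminus \{e\}$. Then
$e \in E(H_e)$, and any induced matching of $H_e$ can replace $e$ in $M$.
So $E(H_e)$ is a strong clique, and $e$ minimises $n(\cdot)$ on it.
Lemma~\ref{lem:edge} gives $n(e) + |E(H_e)| \leq \frac52\Delta^2$.

Every edge of $G$ meets $S(e)$ for some $e \in M$. If it does so for only
one $e$, then it lies in $H_e$. Hence
\[
2|E(G)| \leq \sum_{e \in M} \bigl(n(e) + |E(H_e)|\bigr)
\leq \tfrac52\Delta^2\,\nu_s(G). \qedhere
\]
\end{proof}

\end{document}
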